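\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Vortex percolation]{Do the vortex lines of the XY model percolate?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortex lines of the three-dimensional XY model form a random Eulerian
subgraph of the dual lattice. Since Onsager and Feynman, they have been expected
to percolate in the disordered phase. We prove that they form a unique infinite
network at every temperature above the one where the susceptibility diverges.
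This remains true if lines that meet are joined only with an arbitrarily small
positive probability. The proof rests on a local coupling that increases
connectivity while preserving parity.
\end{abstract}

\maketitle

\section{Introduction}

The XY model gives an angle $\theta_x$ to each site of $\Z^3$, with formal weight
$\exp(\beta\sum_{x\sim y}\cos(\theta_x-\theta_y))$. Measure the increment of
$\theta$ along each edge in $(-\pi,\pi)$. Around a plaquette, the four increments
add up to $0$ or to $\pm2\pi$. In the second case the dual edge through the
plaquette is a \emph{vortex edge}, oriented according to the sign. As many vortex
edges enter each unit cube as leave it, so they form an Eulerian subgraph $\eta$
of the dual lattice. Onsager~\cite{Ons} and Feynman~\cite{Fey} suggested that
superfluid order disappears through the growth of infinitely extended vortex
lines; see Banks, Myerson and Kogut~\cite{BMK} for the lattice version. We prove
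that $\eta$ does percolate in the disordered phase.

We work on $\Z^d$ for any $d\ge3$. When $d\ge4$, $\eta$ denotes the vortex graph
of the slice $\Z^3\times\{0\}^{d-3}$. We first study the law of the spins, then
the geometry of $\eta$.

\medskip
1. Let $\beta_c$ be the supremum of the $\beta$ for which the two-point function
of the free state decays exponentially. It is also the point where the
susceptibility diverges~\cite{Lieb,Riv}, and the \emph{disordered phase} is the
interval $[0,\beta_c)$. (Whether magnetization appears exactly at $\beta_c$ is a
separate question, see~\cite{DL}, which we do not address.)

\begin{theorem}\label{T:measure}
For $0\le\beta<\beta_c$, the XY model has a unique Gibbs measure $\mu_\beta$, and
it is the limit of the measures on tori. Let $A$ depend on the spins in a finite
set $\Delta$, and $B$ on the spins at distance at least $w$ from $\Delta$. Then
\begin{equation}\label{E:mix}
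|\mu_\beta(A\cap B)-\mu_\beta(A)\mu_\beta(B)|\le C|\Delta|e^{-cw}\mu_\beta(B),
\end{equation}
and the same holds on tori, uniformly in their size.
\end{theorem}

The closest result is that of D'Alimonte and Lammers~\cite{DL}, who write the XY
measure in this regime as a factor of independent variables with exponential
tails. We need tails that stay exponential \emph{conditionally on the spins}, so
we build a different coding, from which Theorem~\ref{T:measure} follows.

\medskip
2. To speak of percolation, one has to decide what happens in a cube crossed by
several lines. We use the family of rules of Bittner, Krinner and
Janke~\cite{BKJ}. Fix $p\in[0,1]$. Independently for each cube, with probability
$p$ all its vortex edges are joined, and we call the cube a \emph{knot}. Otherwise
its incoming edges are joined to its outgoing edges by a uniform bijection. The
resulting classes of vortex edges are the \emph{networks}. For $p=1$ (the maximal
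rule) they are the clusters of $\eta$, and for $p=0$ (the stochastic rule) they
are single lines.

\begin{theorem}\label{T:unique}
For $0\le\beta<\beta_c$ and $p\in(0,1]$, there is almost surely at most one
infinite network.
\end{theorem}

Our main result is that this network exists.

\begin{theorem}\label{T:perco}
For $0\le\beta<\beta_c$ and $p\in(0,1]$, there is almost surely an infinite
network. In particular, $\eta$ percolates throughout the disordered phase.
\end{theorem}

The question has mostly been studied by simulation. The case $\beta=0$ is the
random phase model of cosmic strings, which goes back to Vachaspati and
Vilenkin~\cite{VV}. For the maximal rule in $d=3$, Kajantie, Laine, Neuhaus,
Rajantie and Rummukainen~\cite{KLNRR} observe percolation up to
$\beta\approx0.461$, while $\beta_c\approx0.454$. So the converse of
Theorem~\ref{T:perco} is not expected to hold. We know of no earlier proof of
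percolation for any values of the parameters, even $\beta=0$ and $p=1$.

The nearest rigorous results use topology to produce large objects, but not
infinite ones. Aizenman~\cite{Aiz} showed that a planar rotor model without
vortices has slowly decaying correlations. Sheffield and Yadin~\cite{SY} showed
that a three-color version of the random phase model has macroscopic lines for
some parameters. Hansen, Kj\ae r and Klausen~\cite{HKK} obtained polynomial lower
bounds for the supercritical loop $O(1)$ model.

Our proof does not cover the stochastic rule itself, because its constants
degenerate as $p\to0$. For $\beta<\beta_c$ the situation is therefore:
$$
\begin{array}{|c|c|c|}
\hline
p=0 & 0<p<1 & p=1\\
\hline
? & \text{one infinite network} & \text{one infinite network}\\
\hline
\end{array}
$$

\begin{conj}
For $\beta<\beta_c$ and $p=0$, there is almost surely an infinite line.
\end{conj}

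The graph $\eta$ does not have finite energy, and no FKG inequality or
monotonicity in $\beta$ is available for it. Garet, Marchand and
Marcovici~\cite{GMM} met these obstacles for Eulerian percolation on $\Z^2$. Their
idea was to order configurations by their connections instead of their edges,
through a local switch that respects the parity constraint. We apply this idea
with a switch that acts at a vertex rather than on a plaquette: we untie some of
the knots into pairs. This gives a family of models, monotone for connectivity,
with the true model at the top.

Since parity is preserved, a topological argument gives a polynomial lower bound
on connection probabilities for every member of the family. Since connectivity is
monotone, a sharp threshold argument can turn this bound into percolation higher
up in the family. Most of the work consists in showing that the spins have no more
influence on connections than the switches have. For this we use the coding, and
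plaquette flips as in~\cite{GMM}, which we realize with nearly opposite spins.

\section{The XY measure in the disordered phase}

From now on $d$, $\beta<\beta_c$ and $p>0$ are fixed. The constants $c,C>0$ depend
only on them and may change from line to line. Distances are in the supremum norm.
We write $\Lambda_r(x)$ for the ball of radius $r$ around $x$,
$\Lambda_r=\Lambda_r(0)$, $\partial\Lambda_r=\Lambda_r\setminus\Lambda_{r-1}$, and
$E_r$ for the set of edges with an end in $\Lambda_{r-1}$. The XY measure on
$\Lambda_{r-1}$ with boundary spins $\tau$ on $\partial\Lambda_r$ is
$\langle\cdot\rangle_r^\tau$. The spins have \emph{finite energy}: given all the
others, any $m$ of them have a joint density at least $e^{-Cm}$. We ignore null
events, such as two neighbours being exactly opposite.

The Lieb--Rivasseau inequality~\cite{Lieb,Riv} and Ginibre's monotonicity in the
couplings~\cite{Gin} give
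\begin{equation}\label{E:mag}
\langle\cos\theta_0\rangle_r^0\le\sum_{y\in\partial\Lambda_{r-1}}
\langle\cos(\theta_0-\theta_y)\rangle^{\mathrm{free}}_{\Z^d}\le Ce^{-cr}.
\end{equation}
This holds with the same constants at every inverse temperature in $[0,\beta]$,
and therefore so do Lemmas~\ref{L:mono} and~\ref{L:energy} below.

\subsection*{Reflection clusters}
We use the representation of Wolff~\cite{Wol}, whose monotonicity was observed by
Chayes~\cite{Cha}. Write $(\cos\theta_x,\sin\theta_x)=(\sigma_xa_x,\sigma'_xa'_x)$
with $a_x,a'_x\ge0$ and $\sigma_x,\sigma'_x=\pm1$. Given $\theta$, put each edge
$xy$ independently in $\omega$ with probability
$(1-e^{-2\beta a_xa_y})\1_{\{\sigma_x=\sigma_y\}}$, and define $\omega'$ likewise
from $a',\sigma'$. Given $(a,\omega,\omega')$, the signs $\sigma$ and $\sigma'$
are constant on the clusters of $\omega$ and $\omega'$ respectively. They are
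independent and uniform on the clusters that avoid the boundary.

A \emph{wiring} $\xi$ consists of values of $a$ on $\partial\Lambda_r$ and two
partitions of $\partial\Lambda_r$. Let $\nu_r^\xi$ be the law of
$(a,\omega,\omega')$ whose density, with respect to uniform angles $\arccos a_x$,
is proportional to
$$
2^{k(\omega)+k'(\omega')}\prod_{xy\in E_r}e^{-\beta(a_xa_y+a'_xa'_y)}
(e^{2\beta a_xa_y}-1)^{\omega_{xy}}(e^{2\beta a'_xa'_y}-1)^{\omega'_{xy}}.
$$
Here $k$ and $k'$ count clusters after identifying boundary sites according to the
two partitions. Conditioning $\nu_r^\xi$, or the corresponding law on a torus, on
the variables outside a smaller ball gives a measure of the same form. Under
$\langle\cdot\rangle_r^\tau$, the law of $(a,\omega,\omega')$ is
$\nu_r^\xi(\cdot\,|\,\mathcal A)$, where both partitions have one class. The event
$\mathcal A$ says that no path of $\omega$ (resp.\ $\omega'$) joins boundary sites
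with different $\sigma$ (resp.\ $\sigma'$).

\begin{lemma}\label{L:mono}
For every wiring $\xi$,
$$\nu_r^\xi(0\lr\partial\Lambda_r\text{ in $\omega$ or in $\omega'$})\le Ce^{-cr}.$$
Let $y$ be a neighbour of $0$ and
$Y=a_0a_y\1_{\{0\lr y\text{ in }\omega\}}+a'_0a'_y\1_{\{0\lr y\text{ in }\omega'\}}$,
where connections may use the wiring. Then $\nu_r^\xi(Y)$ varies with $\xi$ by at
most $Ce^{-cr}$.
\end{lemma}

\begin{proof}
The density of $a$ is a product of two Ising partition functions, with couplings
$\beta a_xa_y$ and $\beta a'_xa'_y$. Recall that $a'_x$ is a decreasing function
of $a_x$. By the Griffiths inequalities, the logarithm of this density has
nonnegative mixed derivatives in any two coordinates of $a$, including the
boundary ones. By the same inequalities, coarsening the first partition multiplies
the density by an increasing function of $a$. The FKG and Holley
inequalities~\cite{Pre} then show that $a$ is positively associated, and is
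stochastically largest for the boundary condition $\tau=0$. By symmetry it is
smallest for $\tau=\pi/2$. Given $a$, the configuration $\omega$ is an FK-Ising
model, increasing in $a$ and in the wiring. So the same two comparisons hold for
$(a,\omega)$.

For $\tau=0$, association and finite energy give
$\langle\cos\theta_0\rangle_r^0=\nu(a_0\1_{\{0\lr\partial\Lambda_r\text{ in }\omega\}})
\ge c\,\nu(0\lr\partial\Lambda_r\text{ in }\omega)$. The first claim follows from
\eqref{E:mag} and symmetry.

The mean of each term of $Y$ lies between
$\langle\sin\theta_0\sin\theta_y\rangle_r^0$ and
$\langle\cos\theta_0\cos\theta_y\rangle_r^0$. These differ by
$$
\langle\cos(\theta_0+\theta_y)\rangle_r^0
=\langle\cos\theta_0\sin\theta_y+\sin\theta_0\cos\theta_y\rangle_r^{\pi/4}.
$$
For $\tau=\pi/4$ the event $\mathcal A$ always holds. Averaging over $\sigma$
cancels both terms unless $0$ or $y$ is joined to the boundary in $\omega$. So the
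first claim implies the second.
\end{proof}

\subsection*{Arbitrary boundary spins}
The conditioning on $\mathcal A$ breaks monotonicity. We remove it by reducing, in
$d$ steps, the number of sites that feel the boundary. A similar strategy is used
in~\cite{HK} for the loop $O(1)$ model.

\begin{lemma}\label{L:energy}
For a neighbour $y$ of $0$, the quantity
$\langle\cos(\theta_0-\theta_y)\rangle_s^\tau$ varies with $\tau$ by at most
$Ce^{-cs}$.
\end{lemma}

\begin{proof}
We may assume that $s$ is large. Set $w=\lfloor s/4d\rfloor$.

1. For $s/2\le r\le s$, let $W_r$ be the number of sites of $\Lambda_{r-w}$ joined
to $\partial\Lambda_r$ in $\omega$ or in $\omega'$. We claim that, for some
$c_0>0$ and every wiring,
\begin{equation}\label{E:ld}
\nu_r^\xi(W_r\ge m)\le2e^{-c_0m}\qquad(m\ge1).
\end{equation}
Tile space with blocks of side $b$. Call a block in $\Lambda_{r-b}$ bad if it
contains a site $x$ joined to $\partial\Lambda_b(x)$ in $\omega$ or in $\omega'$.
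Among $j$ blocks, at least $j/5^d$ have disjoint $b$-neighbourhoods. By
Lemma~\ref{L:mono}, the $j$ blocks are all bad with probability at most
$(Cb^de^{-cb})^{j/5^d}$.

Each site counted by $W_r$ lies in a connected set of at least $w/2b$ bad blocks.
The number of sets of $j$ blocks whose components are all this large is at most
$C^j(2s+1)^{2dbj/w}$. For fixed $b$ and large $s$, this is at most $(2C)^j$.
Taking $b$ large and summing over $j\ge m/b^d$ gives \eqref{E:ld}.

2. We now work under $\langle\cdot\rangle_s^\tau$. Let $k_r$ be the number of
sites of $\partial\Lambda_r$ joined to $\partial\Lambda_s$, in $\omega$ or in
$\omega'$, without using $E_r$. Given $a$ outside $\Lambda_{r-1}$ and the edges
outside $E_r$, the remaining variables have a law
$\nu_r^\xi(\cdot\,|\,\mathcal A)$. Closing in both configurations the at most
$k_r$ edges of $E_r$ at these sites ensures $\mathcal A$. Hence
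$\nu_r^\xi(\mathcal A)\ge e^{-4\beta k_r}$.

Let $C_1=8\beta/c_0$, and look for the largest $r'\in(r-2w,r-w]$ with
$k_{r'}\le C_1k_r/w$. If there is none, then $W_r\ge\max(w,C_1k_r)$. By
\eqref{E:ld}, this has conditional probability at most
$$2e^{4\beta k_r}e^{-c_0(w+C_1k_r)/2}=2e^{-c_0w/2}.$$
Start from $r=s$ and repeat this step $d$ times, revealing the configuration from
the outside. With probability $1-Ce^{-cs}$ we reach $r\ge s/2$ with
$k_r\le Cs^{d-1}(C_1/w)^d<1$.

So, for $r=\lfloor s/2\rfloor$, we have $k_r=0$ with probability $1-Ce^{-cs}$. On
this event the conditioning on $\mathcal A$ has no effect inside $\Lambda_r$, and
the conditional mean of $\cos(\theta_0-\theta_y)$ is $\nu_r^\xi(Y)$ for some
$\xi$. Lemma~\ref{L:mono} concludes.
\end{proof}

\subsection*{A coding by independent variables}
Let $\mu^N_\gamma$ be the XY measure at inverse temperature $\gamma$ on the torus
of side $N$. We build a jump process that has law exactly $\mu_\gamma^N$ at each
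time $\gamma\in[0,\beta]$. It is a classical analogue of quasi-adiabatic
continuation~\cite{HW}, and we explore it backwards as in~\cite{FFG}.

Let $g_x=\sum_{m=1}^d\cos(\theta_x-\theta_{x+e_m})$ and $G_{x,0}=g_x$. For
$1\le s\le N/2$, set
$$
G_{x,s}=\mu_\gamma^N(g_x\,|\,\text{spins outside }\Lambda_s(x)),\qquad
h_{x,s}=G_{x,s-1}-G_{x,s}.
$$
Then $\sum_sh_{x,s}=g_x-\mu_\gamma^N(g_x)$. The function $h_{x,s}$ depends only on
the spins in $\Lambda_{s+1}(x)$, and has mean zero given the spins outside
$\Lambda_s(x)$. It is bounded by the oscillation of $G_{x,s-1}$, which is
nonincreasing in $s$. Lemma~\ref{L:energy} thus gives
$|h_{x,s}|\le\lambda_s:=Ce^{-cs}$, uniformly in $N$ and $\gamma$.

Let $\mathsf T^\gamma_{x,s}$ be the kernel that redraws the spins of
$\Lambda_s(x)$ with density $1+h_{x,s}/\lambda_s$ with respect to their
conditional law under $\mu^N_\gamma$. Then
\begin{equation}\label{E:kernel}
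\mu_\gamma^N\mathsf T^\gamma_{x,s}=(1+h_{x,s}/\lambda_s)\,\mu_\gamma^N\le2\mu_\gamma^N .
\end{equation}
Start from independent uniform spins. Give each pair $(x,s)$ a Poisson clock of
rate $\lambda_s$, and apply $\mathsf T^\gamma_{x,s}$ when it rings at time
$\gamma$. By \eqref{E:kernel},
$$
\sum_{x,s}\lambda_s(\mu_\gamma^N\mathsf T^\gamma_{x,s}-\mu_\gamma^N)
=\sum_x(g_x-\mu_\gamma^N(g_x))\,\mu_\gamma^N=\partial_\gamma\mu_\gamma^N .
$$
The rates are bounded, so the forward equation has a unique solution, and the law
at time $\gamma$ is $\mu_\gamma^N$. We write $\theta$ for the state at time
$\beta$.

Thus $\theta$ is a function of independent variables $X_i$, indexed by $i=(x,s)$
with $0\le s\le N/2$. For $s=0$, $X_i$ is the initial spin at $x$, and we set
$\Lambda(i)=\{x\}$. For $s\ge1$, $X_i$ is the list of the rings of the clock $i$,
each with a uniform variable used for the redrawing, and we set
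$\Lambda(i)=\Lambda_{s+1}(x)$. Write $z\to y$ if there are sites
$z=z_0,\dots,z_k=y$, with $k\ge0$, and rings of clocks $i_1,\dots,i_k$ at
increasing times, such that $z_{j-1},z_j\in\Lambda(i_j)$ for each $j$.

To compute $\theta_y$, read all the $X_i$ with $y\in\Lambda(i)$ and find the last
ring that redraws $y$. If there is none, return the initial spin. Otherwise,
compute in the same way the spins of the set $\Lambda(i)$ of that ring, just
before it rings. This algorithm reads $X_i$ only if $z\to y$ for some
$z\in\Lambda(i)$. In particular, changing any other $X_i$ does not change
$\theta_y$.

\begin{lemma}\label{L:code}
Almost surely,
$$
\P(z\to y\,|\,\theta)\le Ce^{-c|z-y|},\qquad
\P(\text{the clock $(x,s)$ rings}\,|\,\theta)\le Ce^{-cs}.
$$
\end{lemma}

\begin{proof}
If we insert $k$ extra rings at given times, then by \eqref{E:kernel} the final
law is at most $2^k\mu_\beta^N$. Let $\Gamma(z,z')\le Ce^{-c|z-z'|}$ be the total
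rate of the clocks $i$ with $z,z'\in\Lambda(i)$. For any spin event $A$, Mecke's
formula for Poisson processes gives
$$
\P(z\to y,\ \theta\in A)\le\sum_{k\ge0}\frac{(2\beta)^k}{k!}\,\Gamma^k(z,y)\,\mu_\beta^N(A).
$$
For small $c'$ we have $\sum_{z'}\Gamma(z,z')e^{c'|z-z'|}\le C$, so the matrix
powers satisfy $\Gamma^k(z,y)\le C^ke^{-c'|z-y|}$. This proves the first bound. In
the same way, the probability that $(x,s)$ rings and $\theta\in A$ is at most
$2\beta\lambda_s\mu_\beta^N(A)$.
\end{proof}

\subsection*{Proof of Theorem \ref{T:measure}}
We start on the torus. Let $\Delta^+$ be the $w/2$-neighbourhood of $\Delta$, let
$\Delta'$ be the set of sites at distance at least $w$ from $\Delta$, and let
$I=\{i:\Lambda(i)\subset\Delta^+\}$. Let $F$ be the event that $z\to y$ for some
$z\in\Delta^+$ and $y\in\Delta'$, or for some $z\notin\Delta^+$ and $y\in\Delta$.
By Lemma~\ref{L:code}, $\P(F\,|\,\theta)\le\varepsilon:=C|\Delta|e^{-cw}$.

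Let $A'$ be the event that $A$ occurs when, for all indices outside $I$, the rings
are erased and the initial spins are set to $0$. Let $B'\subset B$ be the event
that $B$ occurs and that computing the spins of $\Delta'$ reads no index of $I$.
Then $A'$ depends on $(X_i)_{i\in I}$ and $B'$ on the other variables. Outside
$F$, they coincide with $A$ and $B$. Therefore
$$
\P(A\cap B)\le\P(A')\P(B')+\varepsilon\P(B)\le(\P(A)+2\varepsilon)\P(B).
$$
Applying this to $A^c$ as well gives \eqref{E:mix} on the torus.

It follows that the probability of $A$ in a large box is within $2\varepsilon$ of
$\mu_\beta^N(A)$ for almost every boundary condition, and by continuity for every
one. This gives uniqueness, convergence of $\mu_\beta^N(A)$ for every local event
$A$, and \eqref{E:mix} in the limit. \hfill$\square$

\section{Uniqueness of the infinite network}

We now index the unit cubes by $\Z^3$, so that their vertices have half-integer
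coordinates. A network \emph{touches} a cube if one of its edges ends there.

In~\cite{GMM}, a chessboard pattern connects all the contours that enter a box.
For vortex lines this cannot be done at a uniformly bounded cost, because a line
may cut through a corner of the box and be almost insensitive to the spins inside.
We show that the difficulty can be confined to twenty cubes.

Let $Q$ be a translate of $\{0,\dots,R\}^3$, with $R\ge20$ even, and use
coordinates relative to $Q$. The \emph{depth} of a cube $y\in Q$ is
$\min_m\min(y_m,R-y_m)$. Cubes of depth $0$ are face, edge or corner cubes,
according to their number of coordinates in $\{0,R\}$. The \emph{special} cubes
are the eight corner cubes and the twelve edge cubes with a coordinate equal to
$3$.

The \emph{inner spins} are the vertices of cubes of $Q$ that belong to no cube
outside $Q$. The \emph{exterior} consists of all the other spins and of the random
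joining choices made in the cubes outside $Q$. A \emph{terminal} is a vortex edge
with exactly one end in $Q$. The box is \emph{clean} if no terminal ends in a
special cube. Terminals and cleanness depend only on the exterior.

\begin{lemma}\label{L:foam}
Let $z\in Q$ have depth at least $8$. Let $V$ be the set of cubes of $Q$ that have
depth at most $6$ or lie on the line through $z$ parallel to $e_1$. Given the
exterior, with probability at least $\exp(-CR^2\log R)$, the restriction of $\eta$
to $V$ has a component $M$ such that:
\begin{itemize}
\item[(a)] $M$ contains $z$ and all cubes of depth $1$, and $M\setminus\{z\}$ is
connected;
\item[(b)] a cube of depth $0$ that is not in $M$ has no vortex edge inside $Q$,
and has no terminal unless it is special.
\end{itemize}
\end{lemma}

\begin{proof}
1. \emph{Nearly opposite spins.} We ask that the inner spins of the cubes of $V$
be $\alpha+\varphi_x$ on one sublattice and $\alpha+\pi+\varphi_x$ on the other,
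with $|\varphi_x|<\delta=c/R$. We choose $\alpha$ at distance more than $\delta$,
modulo $\pi$, from the $O(R)$ exterior spins of the edge cubes. The increment
between two such inner spins $x\sim x'$ is
$$\varphi_{x'}-\varphi_x-\pi\sgn(\varphi_{x'}-\varphi_x).$$
Orient each lattice edge between them towards the larger value of $\varphi$. Then:
\begin{itemize}
\item A plaquette with four such spins carries a vortex if exactly one of its two
pairs of opposite sides is oriented in opposite directions.
\item Consider a plaquette of an edge cube with two inner spins $x,x'$. The other
three increments never reach $\pm\pi$ as $\varphi$ varies. So its vorticity
depends only on the orientation of $xx'$, and is nonzero for one of the two
orientations.
\end{itemize}
Reversing a lattice edge thus flips the dual plaquette around it. Any acyclic
orientation is induced by some ordering of the $\varphi_x$. There are $O(R^2)$
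spins to prescribe, so by finite energy each acyclic orientation is realized with
probability at least $\exp(-CR^2\log R)$.

2. \emph{The orientation.} For $1\le i\le R-1$, let $(m,i)$ denote the plane
$\{x_m=i\}$, with $m$ taken modulo $3$. Each lattice edge between inner spins
crosses exactly one such plane. Rank the planes so that those with $i=3$ are the
highest, those with $i$ even come next, and the rest are the lowest. A plane
$(m,i)$ with $i\ne3$ has two \emph{parents}, both of higher rank:
$$
(m+1,3),\ (m+2,3)\ \text{ if $i$ is even};\qquad
(m+1,2),\ (m+2,4)\ \text{ if $i$ is odd}.
$$
They cut it into four quadrants. We give each quadrant a sign, to be chosen in
Step~4. A plane with $i=3$ has sign $+$ everywhere. An edge $e$ crossing
$H=(m,i)$ points in the direction $\epsilon(-1)^{k}e_m$. Here $\epsilon$ is the
sign at the crossing point, and $k$ is the number of planes $(l,j)$ of higher rank
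than $H$ with $l\ne m$ and $j<x_l(e)$.

This orientation is acyclic. Indeed, let $H$ be the highest plane crossed by a
cycle. The cycle stays on one side of every higher plane, so all its edges across
$H$ point the same way, and it is not a directed cycle.

Consider a plaquette crossing $H$ and a higher plane $H'$. Its two sides across
$H'$ point the same way. Its two sides across $H$ point in opposite ways, unless
possibly $H'$ is a parent of $H$. Call the line of cubes $H\cap H'$ \emph{safe} if
neither plane is a parent of the other. Then every dual edge that lies on a safe
line and joins two cubes of $V$ is a vortex edge. A line is safe whenever its two
fixed coordinates have the same parity, or are both at least $5$.

3. \emph{Cubes of positive depth.} The cubes of $V$ with all coordinates in
$[5,R-1]$ are connected along safe lines. Let $M$ be their component. Removing $z$
does not disconnect it, because both halves of the line through $z$ reach depth
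$6$.

Take a cube of positive depth with some coordinates at most $4$. We can raise one
of these to $5$ by moving in $V$ along safe lines. This is immediate if there is
one such coordinate. If there are three, two have the same parity and we raise the
third. If there are two, say $y_1$ and $y_2$, and one of them has the parity of
$y_3$, we raise the other. In the remaining case $y_1$ and $y_2$ have the same
parity, so we can first move $y_3$ by one step within $[5,R-1]$. By induction all
cubes of $V$ of positive depth are in $M$, which proves (a).

4. \emph{Cubes of depth $0$.} A face cube is in $M$ if it is the end of a safe
line. An edge cube in the plane $(m,i)$ is adjacent to two face cubes. They are
ends of lines $(m,i)\cap(l,j)$ with $j\in\{1,R-1\}$, one for each $l\ne m$. Such a
line is unsafe only if $i=2$ and $m=l+1$, or $i=4$ and $m=l+2$. So one of these
two face cubes is in $M$. If $i\ne3$, the four edge cubes of $(m,i)$ lie in
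different quadrants. By Step~1 we can choose the four signs so that each of these
cubes is joined by a vortex edge to such a face cube.

The cubes of depth $0$ outside $M$ are therefore special cubes or ends of unsafe
lines. No two of these are adjacent. Indeed, the fixed coordinates of an unsafe
line have an odd sum, while a face cube next to a special cube lies on a line with
an even sum. So all the neighbours in $Q$ of such a cube are in $M$, and it has no
vortex edge inside $Q$. A face cube has only one further edge, which is then not a
vortex edge, by parity. This proves (b).
\end{proof}

If all the signs in Step~2 are $+$, every plaquette carries a vortex. With finite
energy, this gives a fact that we use later.
\begin{itemize}
\item[(F)] Given the other spins, the plaquettes of a bounded set all carry
vortices with a probability bounded below in terms of the diameter of the set.
\end{itemize}

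For a cube $z$ and an integer $K\ge1$, we consider the boxes
\begin{align*}
Q_h&=z+h+[-12K,12K]^3\qquad(h\in10\Z^3,\ |h|\le2K),\\
Q^*&=z+[-15K,15K]^3 .
\end{align*}

\begin{lemma}\label{L:clean}
Given the exterior of $Q^*$, the probability that no $Q_h$ is clean is at most
$e^{-cK^3}$.
\end{lemma}

\begin{proof}
The box $Q_h$ is clean if all the spins of its special cubes lie in $(0,\pi/2)$.
These sets of at most $160$ spins are disjoint for distinct $h$, and consist of
inner spins of $Q^*$. There are at least $cK^3$ of them, so finite energy
concludes.
\end{proof}

\subsection*{Proof of Theorem \ref{T:unique}}
By \eqref{E:mix} the model is ergodic, so the number of infinite networks is a
constant $k$. If $Q$ is clean, then with positive probability given the exterior,
the event of Lemma~\ref{L:foam} occurs and all the cubes of $V$ are knots. All the
terminals then belong to one network.

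Suppose that $2\le k<\infty$. By Lemma~\ref{L:clean}, some large box has a
positive probability of being clean and touched by all the infinite networks.
Joining its terminals leaves exactly one infinite network, a contradiction. If
$k=\infty$, we take a clean box touched by three infinite networks, and obtain
with positive probability a network with at least three ends. The counting
argument of Burton and Keane~\cite{BK} excludes this. \hfill$\square$

\section{Percolation properties of vortex networks}

We prove Theorem~\ref{T:perco} by way of a monotone family of models, defined in
Section~\ref{S:coupling}. Lemma~\ref{L:topo} gives a polynomial lower bound for
the whole family. Lemmas~\ref{L:cells} and~\ref{L:bridge} turn near-connections
into pivotal cubes, and Lemma~\ref{L:diff} deduces a differential inequality. We
work on a torus of large side $N$, and no constant depends on $N$.

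\subsection{A coupling that preserves parity and increases connectivity}
\label{S:coupling}

Let $t\in[0,1]$. Each cube receives an independent \emph{mark}, made of a uniform
ordering of its six faces and of one of three types:
\begin{itemize}
\item \emph{knot}, with probability $pt$: all its vortex edges are joined;
\item \emph{oriented}, with probability $1-p$: the $j$-th incoming edge is joined
to the $j$-th outgoing edge;
\item \emph{free}, with probability $p(1-t)$: its vortex edges are joined in
consecutive pairs, regardless of their orientation.
\end{itemize}
Let $\P_t$ be the joint law of the spins and marks. For $t=1$ we recover the
networks of Theorem~\ref{T:perco}. This family has three properties.
\begin{itemize}
\item[(P1)] Raising $t$ turns free cubes into knots, which only merges networks.
\item[(P2)] Every network has even degree at every cube.
\item[(P3)] Applying one reflection of the circle to the eight spins of a cube
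changes neither its unoriented vortex edges nor the way they are joined.
\end{itemize}
From now on $t\in[1/4,3/4]$ unless stated otherwise, and the constants do not
depend on $t$. Every knot or free mark has probability at least $c$, and every
pairing is given by some free mark.

\subsection{Large networks}

The next argument is a four-configuration version of the XOR trick
of~\cite{CGHP,HKK}. Reflection clusters were used for a related purpose
in~\cite{Aiz}. For a box $\Delta$ of cubes and $u,v\in\Delta$, let $A(\Delta,u,v)$
be the event that a chain of successively joined vortex edges inside $\Delta$
touches both $u$ and $v$.

\begin{lemma}\label{L:topo}
For $C\le\ell\le N/100$, there are a box $\Delta$ of side $\ell$ and cubes $u,v$
on two opposite faces of $\Delta$ such that $\P_t(A(\Delta,u,v))\ge c\ell^{-7}$.
\end{lemma}

\begin{proof}
Sample $(a,\omega,\omega')$ along with $\theta$. Let $F$ be the union of the
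clusters of $\omega$ that meet $\{0<x_1<N/2\}$, and $F'$ the union of the clusters
of $\omega'$ that meet $\{0<x_2<N/2\}$. For $i,j\in\{0,1\}$, define $\theta^{ij}$
by reversing $\sigma$ on $F$ if $i=1$, and $\sigma'$ on $F'$ if $j=1$. Each
$\theta^{ij}$ has the law of $\theta$, and we use the same marks for all four. By
Lemma~\ref{L:mono}, with probability at least $4/5$, all the clusters of $\omega$
and $\omega'$ that come within distance $30\ell$ of the origin have diameter at
most $\ell$. Assume that this holds.

Let $\Sigma$ be a horizontal square of plaquettes of side $20\ell+1$, centered
next to the origin. The vorticity of a plaquette has the parity of the number of
its sides $e=xy$ for which the short arc from $\theta_x$ to $\theta_y$ contains
$0$. The indicator of this event is
$$
\chi_e=\1_{\{\sigma'_x\ne\sigma'_y\}}\1_{\{\sigma_{x(e)}=+1\}},
$$
where $x(e)$ is the end of $e$ with the larger value of $a$. Summing over the four
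configurations,
$$
\sum_{i,j}\chi_e^{ij}\equiv
\1_{\{e\text{ has exactly one end in }F'\}}\1_{\{x(e)\in F\}}\pmod2 .
$$
On the boundary of $\Sigma$, the edges with exactly one end in $F'$ lie near the
middles of the two sides that cross $\{x_2=0\}$. There is an odd number of them on
each of these sides. One of the two sides is contained in $F$ and the other is
disjoint from $F$. Hence the number of vortex edges through $\Sigma$, summed over
the four configurations, is odd.

Suppose that in all four configurations every network through $\Sigma$ has
diameter at most $\ell$. Let $\mathcal C$ be one that crosses $\Sigma$ an odd
number of times. By (P2) it also crosses the plane of $\Sigma$ outside $\Sigma$.
So it stays at distance at least $5\ell$ from $\{x_1=0\}$ or from $\{x_2=0\}$. In
the first case, the spins of the cubes it touches are all in $F$ or all outside
$F$. By (P3), $\mathcal C$ is then a network of $\theta^{0j}$ if and only if it is
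one of $\theta^{1j}$. The second case is symmetric. So each such $\mathcal C$
appears in an even number of the configurations, and the sum is even, a
contradiction.

Therefore, with probability at least $1/5$, some network of $\theta$ of diameter
larger than $\ell$ crosses $\Sigma$. Explore it edge by edge from $\Sigma$ until
the explored part has diameter $\ell$. This realizes one of at most $C\ell^7$
events $A(\Delta,u,v)$ of the required form.
\end{proof}

\subsection{From cells to pivotal cubes}

Let $K$ be a large integer, to be fixed in Lemma~\ref{L:cells}, and let $N$ be a
multiple of $16K$. The cubes of $16K\Z^3$ are the \emph{centers}, and the
\emph{cell} of a center $z$ is $z+[-8K,8K]^3$. The boxes $Q_h$ and $Q^*$ around
$z$ contain this cell, contain no other center, and are covered by this cell and
its $26$ neighbours.

For $1\le n\le N/100$, let $T_n$ be the set of centers $z$ with $|z|\ge n$. Let
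$f$ be the indicator that some network touches both $0$ and $T_n$, and let
$\rho_n(t)=\P_t(f=1)$. Let $\Piv_v$ be the event that $f=0$ and that turning $v$
into a knot gives $f=1$. A free cube realizes any given pairing with probability
at least $1/720$, so Russo's formula gives
\begin{equation}\label{E:russo}
\rho_n'(t)\ge\frac p{720}\sum_v\P_t(\Piv_v).
\end{equation}

Thanks to parity, we can fill a box with vortex edges without creating a
connection.

\begin{lemma}\label{L:sep}
Let $Q$ be one of the boxes $Q_h,Q^*$ around a center $z$, and fix its exterior.
Suppose that the exterior has a completion with $f=0$ in which, at each special
cube, all terminals belong to one network. Then, for any spins as in
Lemma~\ref{L:foam} and any marks on $Q\setminus V$, some choice of free marks on
$V$ gives $f=0$.
\end{lemma}

\begin{proof}
In the given completion, color the networks that touch $0$ red and the others
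blue. Keep these colors on all the edges that are not inside $Q$. By (P2), the
number of terminals of each color is even.

Suppose first that $z\ne0$. By Lemma~\ref{L:foam}(b), a cube outside $M$ has an
even number of terminals, all of one color. So an even number of red terminals end
in $M$. Pair them, join each pair by a path in $M\setminus\{z\}$, and color the
sum modulo $2$ of these paths red. Color all the other vortex edges inside $Q$
blue. If $z=0$, do the same with the two colors exchanged.

Each color now has even degree at every cube, and the cubes of $Q\setminus V$ see
only one color. Choose pairings on $V$ that respect the colors. Then every network
has a single color, the edges at $0$ are red, and the edges at $T_n$ are blue.
Hence $f=0$.
\end{proof}

For a family $\cZ$ of sets of cubes, let $f^{\cZ}$ be the value of $f$ after each
set has been contracted to a single knot. Overlapping sets become the same knot,
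and $f^{\cZ}=1$ if $0$ is identified with a cube of $T_n$. Set
$$
D(\cZ)=\{f=0,\ f^{\cZ}=1\},\qquad
\Pi(\cZ)=\sum_ve^{-\mathrm{dist}(v,\cup\cZ)/K}\,\P_t(\Piv_v).
$$
The next lemma is a local modification argument in the manner of Aizenman and
Grimmett~\cite{AG}. The point is that a modification costs roughly the surface of
a box, while the absence of clean boxes costs its volume.

\begin{lemma}\label{L:cells}
There are constants $K$ and $L$ such that, for every family $\cZ$ of cells,
$$\P_t(D(\cZ))\le(4L)^{|\cZ|}\,\Pi(\cZ).$$
\end{lemma}

\begin{proof}
In this proof, $c$ and $C$ do not depend on $K$. Take a cell of $\cZ$, with center
$z$. Let $\cZ^-$ be $\cZ$ without this cell, and let $\cZ^+$ be $\cZ$ together
with the $26$ neighbours of this cell. Let $Q$ be one of the boxes around $z$.
Given its exterior, we can impose the event of Lemma~\ref{L:foam}, and then any
knot or free marks on $V$, with probability at least $1/L_1$, where
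$L_1=\exp(CK^2\log K)$.

1. Fix an exterior of $Q=Q_h$ for which $Q$ is clean and $D(\cZ)$ has positive
conditional probability. Then $f^{\cZ^-\cup\{Q\}}=1$, whatever the interior.
Impose the event of Lemma~\ref{L:foam}, start from the marks of
Lemma~\ref{L:sep}, and turn the cubes of $V$ into knots one at a time. Either
$\Piv_v$ occurs at some stage for some $v\in V$, or $f=0$ at the end. In the
second case, one network contains all the terminals, touches $z$, and touches
every cell that meets $Q$. It plays the role of the contracted box, so
$f^{\cZ^-}=1$. Therefore
$$
\P_t(D(\cZ),\ Q_h\text{ clean})\le
L_1\Big(\sum_{v\in Q^*}\P_t(\Piv_v)+\P_t(D(\cZ^-))\Big).
$$

2. Let $G$ be the event that no $Q_h$ is clean. Let $D'$ be the event that
$D(\cZ)$ occurs and the special cubes of $Q^*$ are knots. Turning these twenty
cubes into knots one at a time, we get
$$
\P_t(D(\cZ)\cap G)\le C\sum_{v\in Q^*}\P_t(\Piv_v)+C\,\P_t(D'\cap G).
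$$
Let $O$ be the set of exteriors of $Q^*$ for which $D'$ has positive conditional
probability. By Lemma~\ref{L:clean}, $\P_t(D'\cap G)\le e^{-cK^3}\P_t(O)$. On $O$
we have $f^{\cZ^+}=1$ whatever the interior, and Lemma~\ref{L:sep} applies. So
$\P_t(O)\le L_1\P_t(D(\cZ^+))$.

3. Adding these bounds, we obtain, with $L=\exp(CK^2\log K)$,
$$
\P_t(D(\cZ))\le L\,\Pi(\cZ)+L\,\P_t(D(\cZ^-))+Le^{-cK^3}\P_t(D(\cZ^+)).
$$
Let $\kappa>0$, and let $\Phi$ be the smallest number such that
$\P_t(D(\cZ))\le\Phi(4L)^{|\cZ|}(\Pi(\cZ)+\kappa)$ for all $\cZ$. It is finite.
Since $D(\emptyset)$ is empty and
$\Pi(\cZ^-)\le\Pi(\cZ)\le\Pi(\cZ^+)\le e^{16}\Pi(\cZ)$,
$$
\Phi\le\tfrac14+\tfrac14\Phi+e^{16}L(4L)^{26}e^{-cK^3}\Phi .
$$
Fix $K$ so large that the last coefficient is at most $1/4$. Then $\Phi\le1$, and
we let $\kappa$ tend to $0$.
\end{proof}

\subsection{Crossing a gap at subexponential cost}

The constants may now depend on $K$ and $L$. Let $\mathcal R$ consist of $0$ and
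of the cubes touched by the networks that touch $0$. Define $\mathcal B$ in the
same way from $T_n$. For a site $x$, let $\mathcal N_r(x)$ be the event that $f=0$
and that both $\mathcal R$ and $\mathcal B$ come within distance $r$ of $x$.

Lemma~\ref{L:cells} closes such a gap at cost $e^{Cr}$, which is too much for the
tails of Lemma~\ref{L:code}. As in the bridges of Duminil-Copin, Goswami,
Rodriguez and Severo~\cite{DGRS}, we cover most of the gap with connections that
are only polynomially unlikely.

\begin{lemma}\label{L:bridge}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for $N$ large and
all $r\ge1$,
$$
\sum_x\P_t(\mathcal N_r(x))\le C_\varepsilon e^{\varepsilon r}\sum_v\P_t(\Piv_v).
$$
\end{lemma}

\begin{proof}
Let $\ell$ be large and $w=\lceil\sqrt\ell\,\rceil$. Take the box of
Lemma~\ref{L:topo}, and reflect it repeatedly in planes parallel to the faces that
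carry $u$ and $v$, at distance $w$ from these faces. We get a row of boxes in
which the images of $u$ and $v$ face each other across gaps of length $2w$. By
symmetry, such a row can be laid along any line parallel to an axis.

Fix two cubes $y,y'$ within distance $r$ of $x$. Join them by three segments
parallel to the three axes, each of length at most $\min(2r,N/2)$. Lay a row along
each segment, and keep the boxes that lie along it at distance more than $3\ell$
from its ends. We obtain boxes $\Delta_1,\dots,\Delta_J$, with $J\le6r/\ell$, at
mutual distance at least $2w$. They carry events $A_i=A(\Delta_i,u_i,v_i)$ of
probability at least $c\ell^{-7}$. There are lattice paths from $y$ to $u_1$, from
each $v_i$ to $u_{i+1}$, and from $v_J$ to $y'$, of total length at most
$2wJ+C\ell$. (If $J=0$, there is one path, from $y$ to $y'$.) Set
$\Delta_0=\{y\}$ and $\Delta_{J+1}=\{y'\}$.

Suppose that $f=0$, $y\in\mathcal R$ and $y'\in\mathcal B$. Let $j$ be the last
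index such that $\Delta_j$ is within distance $w$ of $\mathcal R$. Let $k\ge j$ be
the first index such that $\Delta_k$ is within distance $w$ of $\mathcal B$. The
event that $f=0$ and that $\mathcal R,\mathcal B$ take given values depends only
on the spins and marks of the cubes in these two sets. The boxes $\Delta_i$ with
$j<i<k$ are at distance more than $w$ from them. Apply \eqref{E:mix} to these
boxes in turn, using the independence of the marks. For $\ell$ large, the
conditional probability that all these $A_i$ occur is at least $(c\ell^{-7})^J$.

When they occur, so does $D(\cZ)$, where $\cZ$ is the family of the cells that
meet one of the lattice paths or the $w$-neighbourhood of $\Delta_j\cup\Delta_k$.
This family depends only on $(y,y',j,k)$, which takes at most $Cr^8$ values. It
has at most $CwJ+C\ell^3$ cells, all within distance $C(r+\ell)$ of $x$. Applying
Lemma~\ref{L:cells} and summing over $x$,
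$$
\sum_x\P_t(\mathcal N_r(x))\le C(\ell)\,r^{8+d}
\big(C\ell^7(4L)^{Cw}\big)^{6r/\ell}\sum_v\P_t(\Piv_v).
$$
Since $w/\ell\to0$, it remains to take $\ell$ large enough.
\end{proof}

\subsection{Percolation for $\beta<\beta_c$}

Let $\psi_n(t)$ be the probability that a network touches $0$ and a cube at
distance $n$ from $0$. Set $\psi_0=\rho_0=1$. For $n\le N/100$,
\begin{equation}\label{E:compare}
\rho_n\le\psi_n\le C\rho_n .
\end{equation}
For the second inequality, note that the event defining $\psi_n$ depends only on
the spins and marks of the cubes at distance less than $n$ from $0$. When it
occurs, choose a cube at distance $n$ that is reached from these cubes. A path of
length at most $CK$, starting with a step outwards, leads from it to $T_n$ through
plaquettes that use none of these spins. By (F), with conditional probability at
least $c$ this path consists of vortex edges and knots.

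\begin{lemma}\label{L:diff}
Let $S_n=\rho_0+\dots+\rho_{n-1}$. For $N$ large, $1\le n\le N/100$ and
$t\in[1/4,3/4]$,
$$\rho_n'\ge c\,\frac n{S_n}\,\rho_n .$$
\end{lemma}

\begin{proof}
We use the inequality of O'Donnell, Saks, Schramm and Servedio~\cite{OSSS}, in the
way introduced by Duminil-Copin, Raoufi and Tassion~\cite{DRT,DRT2}. It concerns a
$\{0,1\}$-valued function $f$ of finitely many independent variables, computed by
an algorithm that reads them one at a time, and states that
$$\mathrm{Var}(f)\le\sum_i\delta_i\Inf_i .$$
Here $\delta_i$ is the probability that the variable $i$ is read, and $\Inf_i$ is
the probability that resampling it changes $f$. Our variables are the marks and
the $X_i$.

1. \emph{The algorithm.} Choose $k$ uniformly in $\{1,\dots,n\}$, and explore all
the networks that touch a cube at distance $k$ from $0$. This determines $f$. To
examine a cube, we read its mark and compute its eight spins. A given cube is
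examined with probability at most $\frac2n\sum_{m<n}\psi_m\le CS_n/n$, and whether
it is examined depends only on $k$, $\theta$ and the marks. The variable $X_i$,
with $i=(x,s)$, is read only if $z\to y$ for some $z\in\Lambda(i)$ and some vertex
$y$ of an examined cube. By Lemma~\ref{L:code},
$$\delta_i\le C(s+1)^dS_n/n .$$

2. \emph{The influences.} The influence of the mark of $v$ is at most
$2\P_t(\Piv_v)$. The influence of $X_i$ is twice the probability that resampling
it changes $f$ from $0$ to $1$. Let $r_i\ge s$ be the smallest integer such that
all the sites $y$ with $z\to y$ for some $z\in\Lambda(i)$ lie in
$\Lambda_{r_i-1}(x)$. Only these spins can change. If $f$ goes from $0$ to $1$,
then $\mathcal R$ and $\mathcal B$ each contain a cube with a changed spin, so
$\mathcal N_{r_i}(x)$ occurs.

Given $\theta$ and the marks, the probability that $r_i=r$ and that resampling
changes $X_i$ is at most $Ce^{-cr}$. For $r>2s+4$, this follows from the first
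bound of Lemma~\ref{L:code}. For $r\le2s+4$, it is trivial if $s=0$. If $s\ge1$ it
follows from the second bound, because the old or the new clock has to ring. Hence
$$\Inf_i\le C\sum_{r\ge\max(s,1)}e^{-cr}\,\P_t(\mathcal N_r(x)).$$

3. Apply Lemma~\ref{L:bridge} with $\varepsilon=c/2$, and then \eqref{E:russo}. We
get
$$
\rho_n(1-\rho_n)\le C\,\frac{S_n}n\sum_v\P_t(\Piv_v)\le C\,\frac{S_n}n\,\rho_n' .
$$
Finally $1-\rho_n\ge c$, because by finite energy the cube $0$ has no vortex edge
with probability at least $c$.
\end{proof}

\subsection*{Proof of Theorem \ref{T:perco}}
Let $n$ be large and $N\ge100n$. By Lemma~\ref{L:topo} and \eqref{E:compare},
$\rho_n(1/4)\ge cn^{-7}$. By (P1), $S_n$ is nondecreasing in $t$. Integrating
Lemma~\ref{L:diff} over $[1/4,1/2]$ gives
$$
\frac{cn}{S_n(1/2)}\le\log\frac{\rho_n(1/2)}{\rho_n(1/4)}\le C\log n .
$$
So $S_n(t)\ge\sqrt n$ for $t\ge1/2$. Following~\cite{DRT}, we now sum over scales.
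For $t\in[1/2,3/4]$,
$$
\frac d{dt}\sum_{k=1}^{n-1}\frac{\rho_k}k\ge c\sum_{k=1}^{n-1}\frac{\rho_k}{S_k}
\ge c\sum_{k=1}^{n-1}\log\frac{S_{k+1}}{S_k}=c\log S_n\ge\frac c2\log n .
$$
We integrate, and use $\rho_k(3/4)\le\psi_k(1)$, which follows from (P1). This
gives a constant $c_1>0$ such that
$$\sum_{k=1}^{n-1}\frac{\psi_k(1)}k\ge c_1\log n .$$
The events involved are local. By Theorem~\ref{T:measure} we may let $N$ tend to
infinity, and the inequality holds under $\mu_\beta$ for all large $n$. There,
$\psi_k(1)$ decreases to the probability that an infinite network touches $0$.
This probability is therefore at least $c_1$. By ergodicity, an infinite network
exists almost surely. \hfill$\square$

\end{document}
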